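# The Diameter of a Planar Graph in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the exact diameter, the radius and all eccentricities of a weighted directed planar graph in expected time $n^{1+o(1)}$. The best previous bound was $\tilde O(n^{3/2})$, even for unweighted undirected graphs. The algorithm is a black-box reduction to exact distance oracles, based on farthest-site Voronoi diagrams. We also show that the same running time for diameter in the projective plane, or for the sum of distances in the plane, would solve Exact Triangle on $k$ vertices in time $k^{2.5+o(1)}$.

## 1. Introduction

The *eccentricity* of a vertex $u$ is $\max_v \operatorname{dist}(u,v)$. The *diameter* and the *radius* are the largest and the smallest eccentricity. In general sparse graphs, the diameter requires $n^{2-o(1)}$ time under SETH [19].

Duraj, Konieczny and Potępa [10], and later Chan et al. [8], gave faster algorithms for graphs of bounded distance VC-dimension, which include all minor-free graphs. The paper [10] asks what the true complexity is in such classes, and whether any conditional lower bound holds there. The central case is that of planar graphs, for which the following was known.

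| Authors | Time | Planar graphs |
|---|---|---|
| Cabello [6] | $\tilde O(n^{11/6})$ | weighted, directed |
| Gawrychowski, Kaplan, Mozes, Sharir, Weimann [13] | $\tilde O(n^{5/3})$ | weighted, directed |
| Fredslund-Hansen, Mozes, Weimann [12] | $\tilde O(n^{8/5})$ | unweighted, undirected |
| Zheng, Prigan [21] (November 2026) | $\tilde O(n^{3/2})$ | weighted, directed |

Abboud, Mozes and Weimann [2] asked whether time $n^{1+o(1)}$ is possible or a superlinear lower bound holds. The exponent $3/2$ had been suggested as a target for such a lower bound (see [21]). For planar digraphs, even a near-linear $(1+\varepsilon)$-approximation is very recent [4]. We settle the exponent of the exact problem.

**Theorem 1.** There is a Las Vegas algorithm that, given an $n$-vertex directed planar graph with real arc lengths and no negative cycle, computes all eccentricities, and hence the diameter and the radius, in expected time $n^{1+o(1)}$.

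The one substantial algorithmic result that we import is the following.

**Distance oracle theorem** (Mozes and Prigan [16, Theorem 1.1]). An $n$-vertex directed weighted planar graph can be preprocessed in time $n^{1+o(1)}$ so that the exact distance between any two vertices is reported in time $\log^{2+o(1)} n$.

Our contribution is a reduction that works with any exact oracle. An *operation* means an oracle query or an ordinary computation step.

**Theorem 2.** Let $G$ be an $n$-vertex planar digraph with nonnegative lengths. After $\tilde O(n)$ preprocessing and the construction of $O(\log^2 n)$ distance oracles on $n$-vertex planar digraphs, the following can be done. Given nonempty vertex sets $U$ and $V$, find for every $v\in V$ a vertex $u\in U$ maximizing $\operatorname{dist}(u,v)$. The answer is always correct, and the expected number of operations is
$$(|U|+|V|)\cdot 2^{O(\sqrt{\log n})}.$$

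The result extends to graphs that become planar after deleting $O(1)$ given vertices (Corollary 10). Two other natural extensions face a barrier. In *Exact Triangle* we are given $w_1,w_2,w_3:[k]^2\to\mathbb Z$ with values of size $k^{O(1)}$, and ask whether $w_1(i,j)+w_2(i,l)+w_3(j,l)=0$ for some $i,j,l$.

**Theorem 3.** Let $c\ge1$. Suppose that one of the following can be computed in time $O(n^c)$, for undirected graphs with polynomially bounded positive integer lengths:

- (a) the diameter of a projective-planar graph;
- (b) the Wiener index (the sum of all distances) of a planar graph.

Then Exact Triangle can be solved in randomized time $\tilde O(k^{2c+1/2})$.

The first truly subcubic algorithm for Exact Triangle is recent and has exponent $2.9983$ [3]. We know of none that comes near $2.5$. Projective-planar graphs exclude $K_7$ as a minor. So unless Exact Triangle has exponent at most $2.5$, part (a) is a superlinear lower bound for minor-free graphs, as asked for in [10].

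### Overview

Call the vertices of $U$ *sites* and those of $V$ *targets*. We use random sampling in the style of Clarkson and Shor [9]. The farthest-site Voronoi diagram of a small sample of sites splits the problem into subproblems with far fewer sites each. Three facts make this work.

1. **The diagram is sparse (Section 3).** We extend the graph distances to the whole sphere so that every farthest-site cell is connected. This is a directed, discrete counterpart of the structure that Aronov, van Kreveld, van Oostrum and Varadarajan [5] found for geodesic distance on genus-zero polyhedra.

2. **The diagram need not be constructed (Section 5).** Let $a$ be the sampled site farthest from a target $v$. We replace $v$ by the arc at which the shortest path from $a$ to $v$ enters the cell of $a$. This arc crosses the bisector of two sampled sites. Every site that beats $a$ at $v$ is also "in conflict" with this arc.

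3. **Conflicts can be found by binary search (Section 4).** Along a bisector, the arcs in conflict with a given site form a cyclic interval. A left/right test at one vertex tells us in which direction the interval lies. Bisectors and binary searches along them go back to [6, 13], where the sites lie on $O(1)$ faces. Our sites are arbitrary, and no bisector is precomputed.

## 2. Preliminaries

### Normalization

Let $w\ge 0$ be the given lengths, and assume $n\ge4$. Remove loops and keep a shortest arc from each set of parallel arcs. Add arcs of length $1+\sum_e w(e)$ until the underlying graph is a simple triangulation of the sphere and every edge is present in both directions. Finite distances do not change. Infinite distances become recognizably larger than all finite ones.

We make shortest paths unique as in [11]. Take a spanning tree of the dual graph, rooted at a face $f_\infty$. For a face $f\neq f_\infty$, consider the edge crossed by the tree edge from $f$ to its parent. Let $e$ be the arc of this edge that has $f$ on its left. Let $\zeta(e)$ be the number of faces in the subtree of $f$, and give the reverse arc the value $-\zeta(e)$. Put $\zeta=0$ on all other arcs.

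Then $|\zeta|\le 2n$, and $\zeta$ sums to $1$ around every face other than $f_\infty$. Hence $\zeta$ has nonzero sum around every simple cycle with at least three edges.

Replace $w$ by the positive lengths
$$\ell(e)=w(e)+\varepsilon n\,(8n^2+\zeta(e)).$$
Here $\varepsilon>0$ is so small that all comparisons below are decided lexicographically by the coefficients of $1,\varepsilon,\varepsilon^2$. For real lengths we use the usual model, in which lengths are only added, subtracted and compared, and we store the coefficients separately. Such symbolic perturbation is also used in [16, 21]. For integer lengths that fit in $O(1)$ words, one can instead take $\varepsilon=n^{-10}$ and rescale.

The $\varepsilon$-coefficient of the length of a simple path determines both its number of arcs and its $\zeta$-sum. Suppose that two distinct shortest paths have the same ends, and choose such a pair with the fewest arcs. The two paths are internally disjoint and have equal $\zeta$-sums. They therefore form a simple cycle with $\zeta$-sum zero, which is impossible.

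From now on, $\operatorname{dist}$ refers to $\ell$, and $P(s,s')$ is the unique shortest path from $s$ to $s'$. Give the vertices distinct numbers $\operatorname{id}(u)\in\{0,\dots,n-1\}$, and set
$$d_u(z)=\operatorname{dist}(u,z)+\varepsilon\operatorname{id}(u).$$
A site maximizing $d_u(v)$ is also farthest from $v$ for the original lengths. For distinct sites $a,b$ we have $d_a(z)\ne d_b(z)$ at every vertex $z$, because the $\varepsilon$-coefficients differ modulo $n$. We also have $d_a(a)<d_b(a)$. Finally, the triangle inequality gives
$$z\in P(a,z')\quad\Longrightarrow\quad d_a(z)-d_b(z)\le d_a(z')-d_b(z').\tag{M}$$

### Searching on shortest paths

A distance oracle reports only numbers. We obtain access to the paths by the standard device of isolating one element through subsampling, as in [14].

**Lemma 4.** After building $O(\log^2n)$ oracles, the following holds with probability at least $1-n^{-10}$, simultaneously for all inputs. Given vertices $s,s'$ and a predicate on vertices that is false at $s$ and true at $s'$, we can find an arc $(x,y)$ of $P(s,s')$ such that the predicate is false at $x$ and true at $y$. This takes $O(\log n)$ evaluations of the predicate and $O(\log^3 n)$ further operations.

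*Proof.* Give the arcs distinct integer labels in $[6n,12n)$. For each $j=1,\dots,\lceil\log_2 4n\rceil$, repeat the following $\Theta(\log n)$ times. Mark each arc independently with probability $2^{-j}$, add $\varepsilon^2$ times its label to the length of each marked arc, and build an oracle.

Shortest paths do not change. The $\varepsilon^2$-coefficient of a distance is the sum of the marked labels on the path. It lies in $[6n,12n)$ exactly when one arc of the path is marked, and it then identifies that arc.

On a path with $L\ge1$ arcs, call an arc *central* if at most $3L/4$ arcs precede it and at most $3L/4$ follow it. At least $L/2$ arcs are central. We can test centrality because distances reveal numbers of arcs. If $2L\le 2^j<4L$, the probability that exactly one arc of the path is marked and that this arc is central is at least
$$(L/2)\,2^{-j}\,(1-L2^{-j})\ge 1/16.$$
By a union bound, with the stated probability the oracles reveal a central arc of every shortest path.

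Find a central arc $(x,y)$ of $P(s,s')$. If the predicate is true at $x$, recurse on $(s,x)$. Otherwise, if it is false at $y$, recurse on $(y,s')$. Otherwise return $(x,y)$. ∎

If no oracle reveals a central arc, we find one by Dijkstra's algorithm. The answers are then always correct, and the expected cost changes by at most a constant factor. We do not mention this event again.

We can test whether $z\in P(s,s')$ by checking $\operatorname{dist}(s,z)+\operatorname{dist}(z,s')=\operatorname{dist}(s,s')$. By uniqueness, two shortest paths with the same start meet in a common prefix, and two with the same end meet in a common suffix. So Lemma 4 finds each of the following in $\tilde O(1)$ operations:

- the first and the last arc of a shortest path;
- the last common vertex of $P(a,x)$ and $P(a,x')$, which is the lowest common ancestor of $x$ and $x'$ in the shortest-path tree of $a$;
- the first common vertex of $P(u,x)$ and $P(a,x)$.

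## 3. Farthest-site diagrams are sparse

This section is used only in the analysis.

Let $\Sigma$ be the triangulated sphere. For $p\in\Sigma$ and a vertex $x$, let $\lambda_x(p)$ be the barycentric coordinate of $p$ at $x$. It is zero outside the triangles containing $x$. Define
$$\varphi_a(p)=\min_{x:\ \lambda_x(p)>0}\bigl(d_a(x)-\ln\lambda_x(p)\bigr).$$
This function agrees with $d_a$ at the vertices. It is continuous, since it equals $-\ln\max_x \lambda_x(p)e^{-d_a(x)}$. In the interior of an edge $xy$, parametrized by $s=\ln(\lambda_x/\lambda_y)\in\mathbb R$, we have
$$\varphi_a+\ln\lambda_x=\min\{d_a(x),\ d_a(y)+s\}.\tag{1}$$
The purpose of this interpolation is that it preserves (M).

**Lemma 5.** For every site $a$ and every $p\in\Sigma$, there is a curve from $a$ to $p$ along which $\varphi_a-\varphi_b$ is nondecreasing for all sites $b$ simultaneously.

*Proof.* Let $z$ be a vertex attaining the minimum in $\varphi_a(p)$. Follow $P(a,z)$, and then the straight segment from $z$ to $p$ in a triangle containing $p$.

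Consider an arc $(x,y)$ of $P(a,z)$. As a function of $s$, the right side of (1) has slope $1$ up to a breakpoint and slope $0$ afterwards. The difference of two such functions is monotone. Thus $\varphi_a-\varphi_b$ is monotone along the arc, and by (M) it is nondecreasing from $x$ to $y$.

Along the final segment, every ratio $\lambda_z/\lambda_y$ is nonincreasing. Hence for every site $c$ the function
$$\varphi_c+\ln\lambda_z=\min_y\bigl(d_c(y)+\ln(\lambda_z/\lambda_y)\bigr)$$
is nonincreasing. For $c=a$ it equals $d_a(z)$ at both ends, so it is constant. Therefore $\varphi_a-\varphi_b$ is nondecreasing on the segment too. ∎

For a set $S$ of sites and $a\in S$, the *farthest cell* of $a$ is the open set
$$F_S(a)=\{p\in\Sigma:\ \varphi_a(p)>\varphi_b(p)\text{ for all }b\in S\setminus\{a\}\}.$$

**Lemma 6.** Every nonempty farthest cell is connected.

*Proof.* We use Janiszewski's theorem [18, §1.1]: if $X,Y$ are closed subsets of the sphere and $X\cap Y$ is connected, then two points separated by neither $X$ nor $Y$ are not separated by $X\cup Y$.

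For $b\in S\setminus\{a\}$, let $D_b$ be the closed set $\{\varphi_a\le\varphi_b\}$. Its complement $\{\varphi_b-\varphi_a<0\}$ is connected, because with each point $p$ it contains the curve of Lemma 5 from $b$ to $p$.

Likewise, any set formed from the $D_b$ by unions and intersections contains, with each point $p$, the curve of Lemma 5 from $a$ to $p$. Every such set is therefore connected.

Add the sets $D_b$ one at a time. At each step, Janiszewski's theorem shows that the complement of the union remains connected. The final complement is $F_S(a)$. ∎

Call an ordered pair $(u,a)$ of sites of $S$ a *top pair of $S$* if at some $p\in\Sigma$ the site $u$ is strictly farthest and $a$ is strictly second farthest. That is, $\varphi_u(p)>\varphi_a(p)$, and $\varphi_a(p)>\varphi_c(p)$ for all $c\in S\setminus\{u,a\}$. A top pair of $S$ is also a top pair of every subset of $S$ that contains both sites.

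**Lemma 7.** A set $S$ of sites has at most $25|S|$ top pairs.

*Proof.* Call a top pair $(u,a)$ of $S$ *visible* if $F_S(a)\neq\emptyset$. We first show that the visible pairs, taken as undirected edges, form a planar graph.

Let $O_{ua}$ be the open set on which both $\varphi_u$ and $\varphi_a$ exceed every other $\varphi_c$ with $c\in S$. These sets are disjoint for different unordered pairs. Moreover, $O_{ua}$ meets no farthest cell other than those of $u$ and $a$.

Let $p$ witness a visible pair $(u,a)$. Then $p\in F_S(u)$. The open connected set $F_{S\setminus\{u\}}(a)$ contains both $p$ and $F_S(a)$, so it contains a curve from $p$ into $F_S(a)$. Consider the infimum of the times at which this curve is in $F_S(a)$. Up to and including that time we have $\varphi_u\ge\varphi_a$, so the curve is in $O_{ua}$. Since $O_{ua}$ is open, the curve reaches a point of $F_S(a)$ before leaving $O_{ua}$. Hence $O_{ua}$ contains a simple polygonal arc from $F_S(u)$ to $F_S(a)$.

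Choose one such arc for each undirected edge. By Lemma 6, the endpoints in each cell can be joined by a polygonal tree inside that cell. The trees are pairwise disjoint, the arcs are pairwise disjoint, and the arc of $\{u,a\}$ meets only the trees of $u$ and $a$. Shorten each arc to a minimal subarc joining its two trees, and contract the trees. This gives a planar drawing. There are thus at most $3|S|$ undirected edges and at most $6|S|$ visible pairs.

Now let $\tau$ be the number of all top pairs. For each $a$ that is second in some top pair, fix one such pair $(u_a,a)$. Choose $R\subseteq S$ by keeping each site independently with probability $1/2$.

Consider any of the at least $\tau-|S|$ other top pairs $(u,a)$. With probability $1/8$ we have $u,a\in R$ and $u_a\notin R$. In that case the witness of $(u_a,a)$ lies in $F_R(a)$, so $(u,a)$ is a visible pair of $R$. Hence $(\tau-|S|)/8\le 6\,\mathbb E|R|=3|S|$. ∎

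## 4. Conflicts along a bisector

Fix distinct sites $a,b$. Partition the vertices into
$$A=\{z:d_a(z)<d_b(z)\},\qquad B=\{z:d_b(z)<d_a(z)\}.$$
By (M), $z\in A$ implies $P(a,z)\subseteq A$. So $A$ spans a subtree $T_A$ of the shortest-path tree of $a$, rooted at $a$. Likewise $B$ spans a tree $T_B$ rooted at $b$.

An *$(a,b)$-gate* is an arc $e=(x,y)$ with $x\in A$ and $y\in B$. Both $A$ and $B$ are connected, so the gates are dual to the edges of a simple cycle $\beta$ of the dual graph, the *bisector*. Orient $\beta$ so that it crosses every gate from the right side of the gate to its left side. This orders the gates cyclically.

The *conflict set* of a gate $e=(x,y)$, within the current site set $U$, is
$$K_{ab}(e)=\{u\in U:\ d_u(x)>d_a(x)\ \text{ and }\ d_u(y)>d_b(y)\}.$$
It contains neither $a$ nor $b$.

**Lemma 8.** Any set $E$ of $(a,b)$-gates can be sorted cyclically in $\tilde O(|E|)$ operations. For every site $u$, the gates $e\in E$ with $u\in K_{ab}(e)$ form a cyclic interval of $E$, which may be empty or all of $E$. After sorting, this interval can be found in $\tilde O(1)$ operations.

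*Proof.* We may assume that $|E|\ge 2$ and $u\notin\{a,b\}$.

**Step 1: a side test.** Let $e=(x,y)$ and $e'=(x',y')$ be distinct gates. Let $C(e,e')$ be the oriented simple cycle that follows $e$, then $T_B$ from $y$ to $y'$, then $e'$ backwards, and then $T_A$ from $x'$ to $x$. The bisector crosses this cycle only at $e$ and $e'$. So the open part of $\beta$ from $e$ to $e'$ lies to the left of $C(e,e')$, and the other open part lies to the right.

A *slot* at a vertex is an incident edge or an incident face. The slots at each vertex are cyclically ordered by the embedding, and we store their positions. Let $\sigma$ be a slot at a vertex $r$ that is not an edge of $C(e,e')$. We can decide in $\tilde O(1)$ operations on which side of $C(e,e')$ it lies, as follows.

Suppose that $r\in A$; the other case is symmetric. Let $z$ be the median of $x,x',r$ in $T_A$, which is the deepest of their three pairwise lowest common ancestors. The tree path from $r$ to $z$ meets $C(e,e')$ only at $z$. If $r\ne z$, replace $\sigma$ by the last edge of this path, which lies on the same side. Now $\sigma$ is a slot at $z$. Its side is determined by its position relative to the two edges of $C(e,e')$ at $z$.

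Section 2 supplies all the edges needed. Indeed, the tree edge from $z$ towards another vertex $z'$ is the first edge of $P(z,z')$ if $z\in P(a,z')$, and the last edge of $P(a,z)$ otherwise.

Applying the test to a third gate gives the cyclic order of three gates. So we can sort $E$.

**Step 2: cutting the bisector.** Fix a face $f$ incident with $u$. A forest does not separate the sphere, so some dual path leads from $f$ to $\beta$ without crossing $T_A\cup T_B$. Stop this path at its first face $f^*$ on $\beta$. It then crosses no gate either. Hence $f$ and $f^*$ lie on the same side of every cycle $C(e,e')$.

Order the gates linearly by following $\beta$ from $f^*$, and denote this order by $\prec$. Step 1 gives
$$e'\prec e\quad\Longleftrightarrow\quad f\text{ lies to the left of }C(e,e').\tag{2}$$
We can thus compare gates under $\prec$ without computing $f^*$. A binary search finds the rotation of the sorted list $E$ that agrees with $\prec$.

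**Step 3: a direction test.** Put
$$g(z)=d_u(z)-\min\{d_a(z),d_b(z)\},\qquad h(e)=\min\{g(x),g(y)\}\quad\text{for }e=(x,y).$$
Then $u\in K_{ab}(e)$ if and only if $h(e)>0$.

*Claim.* Given a gate $e$, we can compute in $\tilde O(1)$ operations a direction, "earlier" or "later", such that every gate $e'$ with $h(e')>h(e)$ lies in that direction from $e$ under $\prec$.

Let $\gamma_e$ be the oriented simple path from $a$ to $b$ that consists of $P(a,x)$, the gate $e$, and $P(b,y)$ backwards. Property (M) has two consequences.

- (i) $g\ge h(e)$ at every vertex of $\gamma_e$. Indeed, $g$ is nonincreasing along $P(a,x)$ and along $P(b,y)$.
- (ii) $g=\max\{d_u-d_a,\ d_u-d_b\}$ is nondecreasing along every shortest path from $u$.

Suppose that $g(x)\le g(y)$. The other case is identical, with $(b,y)$ and $(a,x)$ exchanged and the orientations of $\gamma_e$ and $C(e,e')$ kept as they are.

Let $\pi=P(u,x)$. By (ii), $g\le h(e)$ on $\pi$. The path $\pi$ avoids $P(b,y)$, because by (M) a common vertex $r$ would give
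$$g(y)\le d_u(r)-d_b(r)\le d_u(x)-d_b(x)<g(x).$$
Compute the first vertex $z$ of $\pi$ on $P(a,x)$. It is also the first vertex of $\pi$ on $\gamma_e$. Let $\sigma$ be the edge by which $\pi$ enters $z$, or let $\sigma=f$ if $z=u$. In both cases $\sigma$ is a slot at $z$ that is not an edge of $\gamma_e$.

Let $e'=(x',y')$ be any gate with $h(e')>h(e)$. By (i), $\gamma_{e'}$ is disjoint from $\pi$. In particular $z\notin P(a,x')$. If $z=a$, this shows that no such gate exists, and either answer is correct.

Otherwise $z$ is an interior vertex of $\gamma_e$. It lies strictly below the lowest common ancestor of $x$ and $x'$ in $T_A$. So $C(e,e')$ passes through $z$ along the same two edges as $\gamma_e$, and in the same direction. The part of $\pi$ before $z$ avoids $\gamma_e\cup\gamma_{e'}$, which contains $C(e,e')$. Consequently,
$$f\text{ lies to the left of }C(e,e')\quad\Longleftrightarrow\quad\sigma\text{ lies to the left of }\gamma_e\text{ at }z.$$
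The condition on the right does not depend on $e'$, and it can be tested in $\tilde O(1)$ operations. By (2), we answer "earlier" if it holds and "later" if it does not. This proves the claim.

**Step 4: the search.** By the claim, no gate has gates of strictly larger $h$ on both sides. Hence $\{e\in E:h(e)>0\}$ is an interval under $\prec$.

To maximize $h$ on $E$, probe the middle gate of the current range and continue in the direction given by the claim. Until a maximizer is probed, the range contains all maximizers. So the best of the $O(\log n)$ probed gates is a maximizer. If its value is not positive, the interval is empty. Otherwise, two ordinary binary searches starting from it find the ends of the interval. ∎

## 5. The algorithm

Set $\rho=2^{\lceil\sqrt{\log_2 n}\rceil}$ and $t=\lceil 40\rho\ln n\rceil$. The procedure $\mathrm{Far}(U,V)$ returns, for each $v\in V$, the site $u\in U$ maximizing $d_u(v)$. All recursive calls use the same graph and the same oracles.

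Let $m=|U|$ and $\Delta=m/(2\rho)$. If $m\le t$, query all pairs in $U\times V$. Otherwise do the following.

1. **Sample.** Choose a uniformly random subset $S\subseteq U$ of size $t$.

2. **Move each target to a gate.** For each $v\in V$, find the site $a=a(v)\in S$ maximizing $d_a(v)$. The predicate "$a$ is the farthest site of $S$ at $z$" is false at $z=a$ and true at $z=v$. By Lemma 4, find an arc $e=(x,y)$ of $P(a,v)$ such that the predicate is false at $x$ and true at $y$. Among the sites $c\in S$ with $d_c(x)>d_a(x)$, let $b$ maximize $d_c(y)$. Then $e$ is an $(a,b)$-gate. Assign $v$ to the triple $(a,b,e)$.

3. **Find the conflicts.** For each pair $(a,b)$ that occurs, sort its distinct assigned gates cyclically as $e_1,\dots,e_q$. By Lemma 8, compute the conflict interval of every $u\in U\setminus S$. If some assigned gate has more than $\Delta$ conflicts, query all pairs in $U\times V$ and return.

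4. **Form blocks.** Cut each list $e_1,\dots,e_q$ greedily, from left to right, into consecutive blocks. Extend each block for as long as the union of its conflict sets has size at most $2\Delta$.

5. **Recurse.** For each block, let $U'$ be the union of its conflict sets, and let $V'$ be the set of targets assigned to it. If $U'\neq\emptyset$, call $\mathrm{Far}(U',V')$. For each $v$, return the farther of $a(v)$ and the recursive answer, if there is one.

### Correctness

Suppose that $v$ is assigned to $(a,b,e)$ with $e=(x,y)$. Let $u\in U$ satisfy $d_u(v)>d_a(v)$. Since $x$ and $y$ lie on $P(a,v)$, property (M) gives
$$d_u(x)>d_a(x)\qquad\text{and}\qquad d_u(y)>d_a(y)>d_b(y).$$
Thus $u\in K_{ab}(e)\subseteq U'$. The farthest site from $v$ is therefore either $a(v)$ or a member of $U'$. Correctness follows by induction on $m$.

### The size of the subproblems

The choice of $b$ in Step 2 ensures that every assigned triple satisfies
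$$K_{ab}(e)\cap S=\emptyset.\tag{3}$$
There are at most $6n^3$ triples $(a,b,e)$ in all, and their conflict sets do not depend on $S$. A fixed set of more than $\Delta$ sites misses $S$ with probability at most $\exp(-t\Delta/m)\le n^{-20}$. So the exceptional case in Step 3 has probability at most $6n^{-17}$, and it adds $O(1)$ to the expected cost of the call.

**Lemma 9.** The sets $U'$ formed in one call have expected total size at most $1875\,m$.

*Proof.* For a pair $(a,b)$, let $m_{ab}$ be the number of sites with a nonempty conflict interval. We first show that the blocks of this pair satisfy $\sum|U'|\le 3m_{ab}$.

Say that a site *starts* at an index $i\ge2$ if it conflicts with $e_i$ but not with $e_{i-1}$. By Lemma 8, each site starts at most once. Let $e_i,\dots,e_j$ be a block other than the last. More than $2\Delta$ sites conflict with one of $e_i,\dots,e_{j+1}$, and at most $\Delta$ conflict with $e_i$. So more than $\Delta$ sites start in $\{i+1,\dots,j+1\}$.

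These index ranges are disjoint for different blocks. There are thus at most $m_{ab}/\Delta$ blocks other than the last, and together they contribute at most $2m_{ab}$. The last block contributes at most $m_{ab}$.

It remains to show that $\mathbb E\sum_{(a,b)}m_{ab}\le625\,m$. For $u\in U\setminus S$, define
$$S_u=\{a\in S:\ (u,a)\text{ is a top pair of }S\cup\{u\}\}.$$
Suppose that $u\in K_{ab}(e)$ for an assigned triple, with $e=(x,y)$. On the edge $xy$, consider the parameter $s_0=d_a(x)-d_b(y)$. By (1), the sites $c$ are ordered at parameter $s$ according to the values
$$\psi_c(s)=\min\{d_c(x)-d_a(x),\ \ d_c(y)-d_b(y)+s-s_0\}.$$
For $s$ sufficiently close to $s_0$, we have:

- $\psi_a(s)=0$ and $\psi_b(s)=s-s_0$, because $e$ is an $(a,b)$-gate;
- $\psi_u(s)$ is positive and bounded away from zero, because $u\in K_{ab}(e)$;
- $\psi_c(s)$ is negative and bounded away from zero for $c\in S\setminus\{a,b\}$, by (3) and the absence of ties at vertices.

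Just below $s_0$, the three farthest sites of $S\cup\{u\}$ are therefore $u,a,b$, in this order. Just above $s_0$ they are $u,b,a$. It follows that $a,b\in S_u$. It also follows that $(a,b)$ is a top pair of $S$, and hence of $S_u$. By Lemma 7, the site $u$ is counted in $m_{ab}$ for at most $25|S_u|$ pairs. Thus
$$\sum_{(a,b)}m_{ab}\le25\sum_{u\in U\setminus S}|S_u|.$$

Now choose $u$ uniformly from $U\setminus S$. Conditioned on the set $R=S\cup\{u\}$, the site $u$ is uniform in $R$, and $|S_u|$ is the number of top pairs of $R$ whose first entry is $u$. Lemma 7 gives $\mathbb E|S_u|\le25$. So the right side above has expectation at most $625\,m$. ∎

### Proof of Theorem 2

Step 2 takes $\tilde O(t|V|)$ operations. At most $t^2$ pairs $(a,b)$ occur, so Step 3 takes $\tilde O(|V|+t^2m)$ operations.

For Step 4, and for the size check in Step 3, sweep each list and maintain the current conflict set using the ends of the intervals. The set $U'$ of a block consists of the conflict set of its first gate and the sites that start later in the block. The sweep for $(a,b)$ takes time $O(q+m_{ab}+\sum|U'|)=O(q+m)$.

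Apart from recursion, a call therefore takes $\tilde O(t^2(|U|+|V|))$ expected operations.

Each recursive call has at most $2\Delta=m/\rho$ sites, so the depth of the recursion is at most $\sqrt{\log_2 n}$. The target sets of the calls at one depth are disjoint. By Lemma 9, the site sets at depth $j$ have expected total size at most $1875^j|U|$. Since $t=2^{O(\sqrt{\log n})}$, summing over the depths gives $(|U|+|V|)\,2^{O(\sqrt{\log n})}$. ∎

### Proof of Theorem 1

Reverse all arcs, so that we need $\max_u\operatorname{dist}(u,v)$ for each $v$. If the lengths are nonnegative, apply Theorem 2 with $U=V=V(G)$ and the oracles of Mozes and Prigan. Both the construction and the queries take time $n^{1+o(1)}$.

If some lengths are negative, compute in $\tilde O(n)$ time a potential $\theta$ such that all reduced lengths $w(x,y)+\theta(x)-\theta(y)$ are nonnegative [17]. Use the reduced lengths, and give each vertex $u$ a new pendant vertex $\hat u$ with an arc to $u$ of length $\max\theta-\theta(u)$. The graph stays planar. The new distance from $\hat u$ to $v$ is the original distance from $u$ to $v$ plus $\max\theta-\theta(v)$, and this extra term does not depend on $u$. Apply Theorem 2 with the new vertices as sites and the old vertices as targets. ∎

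### Apex vertices

Because Theorem 2 allows arbitrary $U$ and $V$, it combines with orthogonal range searching as used in [7, 15].

**Corollary 10.** Fix $k$. Given a digraph $G$ with polynomially bounded nonnegative integer lengths and a set $X$ of $k$ vertices such that $G-X$ is planar, all eccentricities can be computed in expected time $n^{1+o(1)}$.

*Proof.* Reverse the arcs, and compute all distances from and to $X$. By simultaneous binary search, it suffices to solve the following problem $O(\log n)$ times. Given thresholds $D_v$, decide for every $v\notin X$ whether some $u\notin X$ has $\operatorname{dist}_G(u,v)>D_v$.

This inequality holds exactly when $\operatorname{dist}_{G-X}(u,v)>D_v$ and
$$\operatorname{dist}_G(u,x)+\operatorname{dist}_G(x,v)>D_v\qquad\text{for all }x\in X.$$
For fixed $v$, the displayed conditions form an orthogonal range query on the vectors $(\operatorname{dist}_G(u,x))_{x\in X}$. A range tree expresses the answer as a union of $O(\log^k n)$ canonical sets, drawn from a family of total size $O(n\log^k n)$. For each canonical set $U$, apply Theorem 2 in $G-X$ to $U$ and the targets whose queries use it. These instances have total size $O(n\log^kn)$, and they share the same oracles. ∎

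## 6. Proof of Theorem 3

The notation of this section is independent of the earlier sections, and $k$ is sufficiently large.

### An intermediate problem

Call a $k\times k$ matrix $M$ *supermodular* if $M_{ij}+M_{i+1,j+1}\ge M_{i,j+1}+M_{i+1,j}$ for all $i,j<k$.

**Problem Z.** We are given a supermodular integer matrix $M$ and sets $X_1,\dots,X_{k-1}$ and $Y_2,\dots,Y_k$, each consisting of between $1$ and $k$ integers. All numbers are polynomially bounded. Decide whether $M_{ij}+\xi+\eta=0$ for some $i<k$, $j>1$, $\xi\in X_i$ and $\eta\in Y_j$.

We reduce Exact Triangle to $\tilde O(\sqrt k)$ instances of Problem Z. The reduction uses the fact that a convex sequence can lie largely in the sumset of a small set (compare [20]).

Let $W\ge1$ bound the absolute values of the weights, and let $r=\lfloor\sqrt k\rfloor$. For a positive integer $s$, let $\mu(s)$ be the sum of $\lfloor k^3\ln p\rfloor$ over the prime factors $p$ of $s$, counted with multiplicity. Then
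$$\mu(ss')=\mu(s)+\mu(s')\qquad\text{and}\qquad|\mu(s)-k^3\ln s|\le\log_2s.$$
For $s\le2k$, it follows that $2\mu(s+1)-\mu(s)-\mu(s+2)\ge\Omega(k)-O(\log k)\ge1$.

Split the range of the index $l$ into $O(\sqrt k)$ groups of size at most $r$. For each group $L$, define
$$
\begin{aligned}
M_{ij}&=k\,\bigl(w_1(i,j)-4W\mu(i+j)\bigr),\\
X_i&=\{k\,(w_2(i,l)+4W\mu(s))+l:\ l\in L,\ s\in[r]\},\\
Y_j&=\{k\,(w_3(j,l)+4W\mu(s))-l:\ l\in L,\ s\in[r]\}.
\end{aligned}
$$
The inequality for $\mu$ makes $M$ supermodular.

Suppose that $M_{ij}+\xi+\eta=0$. Reducing modulo $k$ shows that $\xi$ and $\eta$ use the same $l$. The weight of the triangle $(i,j,l)$ is then a multiple of $4W$ of absolute value at most $3W$, so it is zero. Conversely, a zero triangle with $l\in L$, $i<k$ and $j>1$ gives a solution whenever $i+j=ss'$ for some $s,s'\in[r]$.

Before building the instances, permute the indices $i$ and the indices $j$ independently at random. The products of two primes from $(r/2,r]$ take $\Omega(k/\log^2k)$ distinct values in $(r^2/4,k]$. Each such value equals $i+j$ for $\Omega(k)$ admissible pairs. So a fixed zero triangle is detected with probability $\Omega(1/\log^2k)$, and $O(\log^3k)$ repetitions suffice.

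It remains to solve Problem Z using $O(1)$ diameter or Wiener index computations on graphs with $O(k^2)$ vertices.

### A grid gadget

The gadget is in the spirit of Abboud and Dahlgaard [1]. Let $N$ be an integer exceeding the absolute values of all numbers in the instance. Put $R=20kN$ and $H=100kR$.

Take the $k\times k$ grid. Give the edge from $(i,j)$ to $(i,j+1)$ length $R$. Give the edge from $(i,j)$ to $(i+1,j)$ length $R+M_{ij}-M_{i+1,j}$. Attach a terminal $p_i$ to $(i,1)$ by an edge of length $Ri$. Attach a terminal $q_j$ to $(k,j)$ by an edge of length $R(k+1-j)+M_{kj}$. Call this graph $\Gamma$.

Since $R>8kN$, shortest paths in the grid have the fewest possible edges. By supermodularity, the lengths of the edges between two consecutive rows are nonincreasing in $j$. So a shortest path from $(i,1)$ to $(k,j)$ follows row $i$ and then column $j$. Summing its lengths gives
$$\operatorname{dist}_\Gamma(p_i,q_j)=2kR+M_{ij}.$$
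Paths along the first column and the last row give
$$\operatorname{dist}_\Gamma(p_i,p_{i'}),\ \operatorname{dist}_\Gamma(q_j,q_{j'})\le2(k-1)R+2N\qquad(i,i'<k;\ \ j,j'>1).\tag{4}$$
All distances in $\Gamma$ are at most $5kR$.

For each $i$ and $\xi\in X_i$, add a *row connector*, joined to $p_i$ by an edge of length $H+\xi$. For each $j$ and $\eta\in Y_j$, add a *column connector*, joined to $q_j$ by an edge of length $H+\eta$.

### (a) Diameter

The matrix $-M$ becomes supermodular when its columns are reversed. So there is a second gadget $\Gamma'$ with $\operatorname{dist}_{\Gamma'}(p'_i,q'_j)=2kR-M_{ij}$. Join each row connector also to its $p'_i$, with length $H-\xi$. Join each column connector also to its $q'_j$, with length $H-\eta$. Finally, attach a leaf to every connector by an edge of length $H$.

Draw the two gadgets in two discs. The row connectors fit in one band between the discs, and the column connectors fit in a second band. Two discs joined by two bands form an annulus or a Möbius band, so the graph is projective-planar.

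A path between two connectors that passes through a third has length at least $4(H-N)$, so it is not shortest. The distance between a row connector and a column connector is therefore
$$2H+2kR-|M_{ij}+\xi+\eta|\ \ge\ 2H+2kR-3N.$$
By (4), two connectors of the same kind are at distance at most $2H+2(k-1)R+4N$, which is smaller. Two vertices that are not both among the attached leaves are at distance at most $3H+2N+10kR<4H$. Hence the diameter is
$$4H+2kR-\min|M_{ij}+\xi+\eta|,$$
and this value decides Problem Z.

### (b) Wiener index

Start again from $\Gamma$ and its connectors. Add one vertex $o$ in the outer face. Join it to every connector with length $H+kR$, and to $p_1$ with length $H$. The graph is planar.

All distances are at most $2H+2kR$, and distances between non-connectors are at most $H+5kR$. A path with an interior connector has length at least $2(H-N)$, and at least $3(H-N)$ if one of its ends is also a connector. So no shortest path has an interior connector.

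Deleting connectors therefore preserves all remaining distances. Let $\sigma$ be the sum of the distances between row connectors and column connectors. Inclusion–exclusion gives $\sigma$ from four Wiener indices: those of the graphs that keep both kinds of connectors, only one kind, or neither.

The distance between a row connector and a column connector is
$$2H+2kR+\min\{0,\ M_{ij}+\xi+\eta\}.$$
For $\delta\in\{-1,0,1\}$, let $\sigma_\delta$ be the value of $\sigma$ after adding $\delta$ to every entry of $M$, with $N,R,H$ unchanged. For an integer $x$, the expression
$$2\min\{0,x\}-\min\{0,x+1\}-\min\{0,x-1\}$$
equals $1$ if $x=0$, and $0$ otherwise. So $2\sigma_0-\sigma_1-\sigma_{-1}$ is the number of solutions of Problem Z.

In both cases we solve $\tilde O(\sqrt k)$ instances with $O(k^2)$ vertices each, in total time $\tilde O(k^{2c+1/2})$. ∎
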